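\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\wst}{\mathrm{waist}}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\p}{\partial}

\begin{document}

\title{The Codimension Two Waist of Manifolds\\ with a 1-form Spectral Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{intro}

Let $M^n$ be a closed, connected Riemannian manifold of \emph{bounded geometry}: its sectional curvatures lie in $[-1,1]$ and its injectivity radius is at least $1$. If the Laplacian on functions has a definite spectral gap, then Buser's inequality \cite{Buser} shows that every Lipschitz function on $M$ has a level set of area at least a constant times $\vol(M)$.

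For maps to the plane, the corresponding hypothesis is a spectral gap on 1-forms. It is natural to ask whether this again forces a fiber of size proportional to $\vol(M)$ and, if not, what it does force. We answer both questions in every dimension $n\geq 3$. The optimal power of the volume is $\frac12$.

\subsection{Main results}

Let $\mathcal{H}^k$ denote Hausdorff measure. The \emph{codimension two waist} of $M$ is
\[
\wst(M):=\inf_{f}\ \sup_{p\in\IR^2}\mathcal{H}^{n-2}\big(f^{-1}(p)\big),
\]
where $f$ runs over all Lipschitz maps $M\to\IR^2$, with no bound on the Lipschitz constant.

Let $\lambda(M)$ be the bottom of the spectrum of the Hodge Laplacian on 1-forms. It is positive exactly when $b_1(M)=0$. In that case it is the smaller of the first positive eigenvalue on functions and the first eigenvalue on coexact 1-forms.

\begin{theorem}[Spectral Lower Bound for the Waist]\label{lower}
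Let $n\geq3$ and $0<\lambda\leq1$. Let $M^n$ have bounded geometry and satisfy $\lambda(M)\geq\lambda$. Then
\[
\wst(M)\geq c_n\,\lambda^2\,\vol(M)^{\frac12+\frac{\sqrt\lambda}{2n}},
\]
where $c_n>0$ depends only on $n$.
\end{theorem}

Our principal result is that $\frac12$ cannot be replaced by any larger number.

\begin{theorem}[Spectral Expanders with Small Waist]\label{upper}
Let $n\geq3$ and $\epsilon>0$. There are $\lambda>0$ and closed oriented $n$-manifolds $M_j$ of bounded geometry such that
\[
\vol(M_j)\to\infty,\qquad \lambda(M_j)\geq\lambda,\qquad \wst(M_j)\leq\vol(M_j)^{\frac12+\epsilon}.
\]
\end{theorem}

When $n=3$, the $M_j$ are rational homology spheres. By Hodge duality, their positive Laplace eigenvalues in \emph{all} degrees are then at least $\lambda$.

Call a sequence of closed $n$-manifolds $M_j$ of bounded geometry a \emph{spectral expander} if $\vol(M_j)\to\infty$ and $\inf_j\lambda(M_j)>0$. The two theorems combine as follows.

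\begin{corollary}[The Critical Exponent]
Let $n\geq3$. The infimum of
\[
\liminf_{j\to\infty}\frac{\log\wst(M_j)}{\log\vol(M_j)}
\]
over all $n$-dimensional spectral expanders equals $\frac12$. It is not attained.
\end{corollary}

\subsection{Motivation: Relationship to high dimensional expanders}\label{motivation}

Waist inequalities go back to Gromov \cite{GromovFilling}. A waist proportional to the volume is the Riemannian counterpart of his topological overlap property \cite{GromovExpanders}. Comparing such properties with spectral ones is a basic theme in the theory of high dimensional expanders; see \cite{Lubotzky}. For simplicial complexes, a concentrated spectrum implies overlap for affine maps \cite{PRT}, while a spectral gap does not imply coboundary expansion over $\mathbb{F}_2$ \cite{GW}.

Linear waist inequalities in codimension two are known for the 3-manifolds constructed by Zung \cite{Zung}, for octonionic hyperbolic manifolds by Fr\k{a}czyk and Lowe \cite{FL}, and for the following large class.

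\begin{theorem}[Bader--Sauer \cite{BS}]
Let $M_0$ be a closed Riemannian manifold whose fundamental group has property (T). There is $c>0$ such that every real analytic map from a finite cover $M$ of $M_0$ to $\IR^2$ has a fiber of volume at least $c\cdot\vol(M)$.
\end{theorem}

Zung's manifolds and these covers also have a uniform 1-form gap. However, the arguments of \cite{Zung,BS} use isoperimetric inequalities in $L^1$, whereas a spectral gap is an inequality in $L^2$. Passing from $L^2$ to $L^1$ by Cauchy--Schwarz, as Lipnowski and Stern do in \cite[\S6]{LS}, costs a factor $\sqrt{\vol(M)}$. Thus the existing methods place the waist of a spectral expander between $\sqrt{\vol(M)}$ and $\vol(M)$, up to constants. We know of no earlier example in which it is sublinear. Theorem \ref{lower} improves the lower end of this range by a power, and Theorem \ref{upper} shows that the improvement must disappear as $\lambda\to0$.

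\begin{remark}
Our examples carry explicit metrics of variable curvature. We do not decide whether they can be taken hyperbolic; see \cite{AAGLZ} for spectral gaps on hyperbolic 3-manifolds. We also do not claim that the term $\frac{\sqrt\lambda}{2n}$ has the optimal order in $\lambda$.
\end{remark}

\subsection{Outline}
\begin{itemize}
\item In \S\ref{primitives}, we bound primitives of exact 2-forms in $L^1$ in terms of $\lambda(M)$.
\item In \S\ref{waistbelow}, we turn this into a waist inequality and prove Theorem \ref{lower}.
\item In \S\ref{complexes}, we set up combinatorial versions of the gap and the waist.
\item \S\ref{concentrate} contains the main construction. We take many parallel copies of the 1-skeleton of an expanding 2-complex. The $m$ copies of the boundary of a triangle are then filled all at once, by cells which together cover the triangle only about $\sqrt m$ times. This preserves the gap up to a constant, and can be iterated.
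\item In \S\ref{manifolds}, we pass from complexes to manifolds and prove Theorem \ref{upper}.
\item In \S\ref{applications}, we show that Theorem \ref{lower} has no analogue for $b_1(M)>0$ or in codimension three.
\end{itemize}
A norm without a subscript is an $L^2$ or $\ell^2$ norm.

\section{$L^1$ estimates for primitives}\label{primitives}

Let $\rho(M)$ be the least constant such that every smooth 1-form $\alpha$ satisfies
\begin{equation}\label{rho}
\inf_{\phi\in C^\infty(M)}\|\alpha-d\phi\|_{L^1}\leq\rho(M)\,\|d\alpha\|_{L^1}.
\end{equation}
By mollification, \eqref{rho} also holds whenever $\alpha$ and its weak derivative $d\alpha$ are bounded and measurable. We improve on the Cauchy--Schwarz bound for $\rho(M)$ by inserting an exponential weight, following Agmon \cite{Agmon}.

\begin{proposition}\label{green}
Under the hypotheses of Theorem \ref{lower},
\[
\rho(M)\leq C_n\,\lambda^{-1}\,\vol(M)^{\frac12-\frac{\sqrt\lambda}{2n}}.
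\]
\end{proposition}

\begin{proof}
The Laplacian $\Delta$ on 1-forms is invertible, and $\alpha-\Delta^{-1}d^*d\alpha$ is exact. For every 1-form $\beta$,
\[
\langle\Delta^{-1}d^*d\alpha,\beta\rangle=\langle d\alpha,du\rangle,\qquad\text{where } u:=\Delta^{-1}\beta.
\]
It therefore suffices to bound $\|du\|_{L^\infty}$ when $\beta$ is smooth and $\|\beta\|_{L^\infty}\leq1$.

Fix $x\in M$. Put $\kappa=\sqrt\lambda/2$ and $\psi=e^{-\kappa\,\mathrm{dist}(x,\cdot)}$. Integration by parts gives
\begin{align*}
\lambda\|\psi u\|^2&\leq\|d(\psi u)\|^2+\|d^*(\psi u)\|^2
=\langle\psi^2u,\Delta u\rangle+\big\|\,|d\psi|\,u\big\|^2\\
&\leq\|\psi u\|\,\|\psi\|+\tfrac\lambda4\|\psi u\|^2.
\end{align*}
Hence $\|u\|_{L^2(B(x,1))}\leq 4\lambda^{-1}\|\psi\|$. Volume comparison gives $\int_Me^{-n\,\mathrm{dist}(x,\cdot)}\leq C_n$. By H\"older's inequality,
\[
\|\psi\|^2\leq\Big(\int_Me^{-n\,\mathrm{dist}(x,\cdot)}\Big)^{2\kappa/n}\vol(M)^{1-2\kappa/n}\leq C_n\vol(M)^{1-\sqrt\lambda/n}.
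\]
Finally, the interior $W^{2,q}$ estimate in harmonic coordinates, with $q>n$, gives
\[
|du|(x)\leq C_n\big(\|u\|_{L^2(B(x,1))}+\|\Delta u\|_{L^\infty}\big).
\]
Since $\vol(M)$ is bounded below in terms of $n$, the proposition follows.
\end{proof}

\section{Bounding the waist below}\label{waistbelow}

Let $h(M)$ be the Cheeger constant. Every real Lipschitz function $u$ with mean $\bar u$ satisfies
\begin{equation}\label{cheeger}
\|u-\bar u\|_{L^1}\leq\frac{2}{h(M)}\|du\|_{L^1}.
\end{equation}

The principle that $L^1$ expansion controls the waist is due to Gromov, and is used with real coefficients in \cite{Zung,BS}. We prove a version with an explicit constant, valid for all Lipschitz maps and without curvature assumptions. The step which finds a complex valued function of mean zero is familiar from min-max theory for the Ginzburg--Landau energy \cite{DStern}.

\begin{proposition}\label{hrho}
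Every closed, connected Riemannian manifold of dimension $n\geq2$ with $b_1(M)=0$ satisfies
\[
\wst(M)\geq\frac{h(M)\,\vol(M)}{4\pi\,\rho(M)}.
\]
\end{proposition}

\begin{proof}
Write $\rho=\rho(M)$ and $h=h(M)$. Let $f:M\to\IC$ be Lipschitz, and suppose that all fibers have $\mathcal{H}^{n-2}$-measure at most $w<\infty$. Fix $\tau>0$. Let $d\vartheta$ be the angular form on $\IC\setminus\{0\}$. Choose $R>\max|f|+1$ so large that $\|(f-p)^*d\vartheta\|_{L^1}<\tau$ when $|p|=R$.

\emph{Cutting off the fibers.} Each fiber is compact and $\mathcal{H}^{n-1}$-null. So it is covered by finitely many open balls whose radii $r_i$ have $\sum r_i^{n-1}$ as small as we wish. Hence there is a Lipschitz function $\chi:M\to[0,1]$ vanishing near the fiber, with
\begin{equation}\label{cutoff}
\|1-\chi\|_{L^1}+\|d\chi\|_{L^1}<\tau.
\end{equation}
A neighborhood of $f^{-1}(p)$ contains the preimage of a neighborhood of $p$. By the Lebesgue number lemma, there is $\eta\in(0,1)$ such that, for every $|p|\leq R$, some such $\chi$ vanishes on $\{|f-p|\leq\eta\}$.

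\emph{Choosing phases.} Let $g(z)=\sigma(|z|)z/|z|$, where $\sigma$ is smooth and nondecreasing, is linear near $0$ with $\sigma(0)=0$, and equals $1$ on $[\eta,\infty)$. The form $\omega=\sigma(|z|)^2d\vartheta$ is smooth on $\IC$, and $d\omega$ is nonnegative with integral $2\pi$. Put $j_p=(f-p)^*\omega$. The coarea formula gives
\[
\|dj_p\|_{L^1}=\int_{z\in\IC}\mathcal{H}^{n-2}\big(f^{-1}(p+z)\big)\,d\omega\leq2\pi w.
\]
So for each $p$ there is a smooth real function $\phi_p$ with
\begin{equation}\label{phase}
\|j_p-d\phi_p\|_{L^1}<2\pi\rho w+\tau.
\end{equation}
This condition is open in $p$ and convex in $\phi_p$, and $\phi_p=0$ satisfies it when $|p|=R$. Using a partition of unity on the disc $|p|\leq R$, we may therefore choose $\phi_p$ continuous in $p$ and zero for $|p|=R$.

\emph{A function of mean zero.} Define
\[
m(p)=\int_Mg(f-p)\,e^{-i\phi_p}.
\]
For $|p|=R$, the number $-m(p)/p$ has positive real part. So $m$ has winding number $1$ on this circle, and it vanishes at some point $p$ of the disc. For this $p$ and the corresponding cutoff, put
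\[
v=\chi\,g(f-p)\,e^{-i\phi_p}.
\]
Then $|v|=\chi$ and $|\int_Mv|<\tau$. Writing $v_0$ for the mean of $v$, we get $\|v-v_0\|_{L^1}\geq\vol(M)-2\tau$.

Where $\chi>0$, the differential of $\arg v$ is $j_p-d\phi_p$. Thus, for real $t$,
\[
|d\,\mathrm{Re}(e^{it}v)|\leq|d\chi|+|\mathrm{Im}(e^{it}v)|\cdot|j_p-d\phi_p|\qquad\text{almost everywhere.}
\]
Apply \eqref{cheeger} to $\mathrm{Re}(e^{it}v)$ and average over $t\in[0,2\pi]$. Using \eqref{cutoff} and \eqref{phase}, we obtain
\[
\frac2\pi\big(\vol(M)-2\tau\big)\leq\frac2h\Big(\tau+\frac2\pi(2\pi\rho w+\tau)\Big).
\]
Letting $\tau\to0$ gives $h\,\vol(M)\leq4\pi\rho w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
The first positive eigenvalue on functions is at least $\lambda$. Buser's inequality \cite{Buser} bounds it above by $2(n-1)h(M)+10h(M)^2$. Hence $h(M)\geq c_n\lambda$. Now combine Propositions \ref{green} and \ref{hrho}.
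\end{proof}

\section{Expansion and planar multiplicity of 2-complexes}\label{complexes}

\subsection{Expanding complexes}

A \emph{polygonal complex} $Z$ is a finite CW complex of dimension at most $2$ whose faces are attached along closed edge paths. We orient all cells and write $|Z|$ for the number of vertices. Cochains are real, the cells form an orthonormal basis, and $\delta$ is the coboundary. We say that $Z$ has \emph{degree at most $D$} if every face has at most $D$ sides and every vertex lies in at most $D$ closed cells.

\begin{define}
A polygonal complex of degree at most $D$ is a \emph{$D$-expander} if all $\phi\in C^0(Z)$ and $\alpha\in C^1(Z)$ satisfy
\begin{align}
\min_{c\in\IR}\|\phi-c\|&\leq D\|\delta\phi\|,\label{gap0}\\
\min_{\psi\in C^0(Z)}\|\alpha-\delta\psi\|&\leq D\|\delta\alpha\|.\label{gap1}
\end{align}
\end{define}

Let $Z^\Delta$ denote the second barycentric subdivision of $Z$. It is a simplicial complex.

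\begin{lemma}\label{subdivide}
If $Z$ is a $D$-expander, then $Z^\Delta$ is a $D'$-expander, where $D'$ depends only on $D$.
\end{lemma}

\begin{proof}
The degree of $Z^\Delta$ is bounded. Each old edge becomes a path of length $4$, and each new vertex lies within bounded distance of an old one. This gives \eqref{gap0}.

Let $\alpha\in C^1(Z^\Delta)$. Summing along old edges gives $\bar\alpha\in C^1(Z)$ with $\|\delta\bar\alpha\|\leq C\|\delta\alpha\|$. After subtracting a coboundary, we may assume that $\|\bar\alpha\|\leq C\|\delta\alpha\|$ and that $\alpha$ is evenly distributed along each old edge. In each face, choose a forest joining every interior vertex to the boundary by a unique path. Subtracting the coboundary of a function supported on interior vertices, we make $\alpha$ vanish on these forests. Every other interior edge closes up, through the forest and the boundary, to a loop which bounds in its face. Hence $\|\alpha\|\leq C\|\delta\alpha\|$.
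\end{proof}

The group $\Gamma=\mathrm{SL}_3(\IZ)$ is finitely presented and has property (T). In particular, $H^1(\Gamma,V)=0$ for every orthogonal representation $V$ on a real Hilbert space \cite{BHV}. Fix a finite presentation complex of $\Gamma$. Let $\mathcal{E}$ be the family of its covers with deck groups $\mathrm{SL}_3(\IZ/2^j)$, $j\geq1$. These have $168\cdot256^{j-1}$ vertices. The next lemma is well known; we recall the ultraproduct argument, as in \cite{BS}.

\begin{lemma}\label{kazhdan}
There is $D_0$ such that every $E\in\mathcal{E}$ is a $D_0$-expander.
\end{lemma}

\begin{proof}
The degrees are bounded, and property (T) gives \eqref{gap0}. Suppose that \eqref{gap1} fails for every constant. Then there are unit 1-cochains $\alpha_k$ on members of $\mathcal{E}$ with $\delta^*\alpha_k=0$ and $\|\delta\alpha_k\|\to0$. Regard them as cochains on the presentation complex with coefficients in the regular representations of the deck groups. In an ultraproduct $V$ of these representations, they define a unit cocycle orthogonal to all coboundaries. This contradicts $H^1(\Gamma,V)=0$.
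\end{proof}

\begin{lemma}\label{tree}
Let $b\geq2$. There are $\ell$ and $c>0$, depending only on $b$, with the following property. For every sufficiently large $E\in\mathcal{E}$, there is $r\geq1$ with
\[
c|E|\leq b^r\leq|E|,
\]
and an injection from the vertices of the complete rooted $b$-ary tree of depth $r$ to the vertices of $E$, taking adjacent vertices to vertices at distance at most $\ell$.
\end{lemma}

\begin{proof}
We use the theorem of Friedman and Pippenger \cite{FP}: if every set $S$ of at most $2k-2$ vertices in a nonempty graph has at least $(d+1)|S|$ neighbors, then the graph contains every tree with $k$ vertices and maximal degree at most $d$.

Apply \eqref{gap0} to indicator functions. It shows that passing to the 1-neighborhood enlarges any set of at most $|E|/2$ vertices by a definite factor. So for some $\ell=\ell(b)$, the $\ell$-neighborhood of $S$ has at least $(b+3)|S|$ vertices whenever $|S|\leq|E|/(2b+6)$. Take $r$ maximal with $4b^r\leq|E|/(2b+6)$. The tree has at most $2b^r$ vertices. Apply the theorem, with $d=b+1$, to the graph joining distinct vertices of $E$ at distance at most $\ell$.
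\end{proof}

\subsection{Planar multiplicity}

\begin{define}
Let $P$ be a finite simplicial complex. Consider a linear subdivision $T$ of $P$ and a map $f:P\to\IR^2$ which is affine on the simplices of $T$. Take the largest number of closed simplices of $T$, of all dimensions, whose images have a common point. The \emph{planar multiplicity} $\mult(P)$ is the minimum of this number over all pairs $(T,f)$.
\end{define}

We count simplices of $T$, not of $P$. Thus a face which is wrapped $d$ times over a point contributes at least $d$, as it would to the volume of a fiber.

A small perturbation of the images of the vertices does not increase the count, since finitely many compact sets with empty intersection keep that property. We may therefore assume that $f$ is \emph{generic}: no three vertices have collinear images, and no three edges have images with a common interior point. If $P$ has degree at most $D$ and $f$ is generic, then
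\begin{equation}\label{generic}
\#\{\sigma\in T:\ \sigma\subset P^{(1)},\ p\in f(\sigma)\}\leq D+3\qquad\text{for all }p\in\IR^2.
\end{equation}

\begin{lemma}\label{pullback}
Let $X$ be a simplicial complex of dimension at most $2$ and degree at most $D$. Let $q:P\to X$ be simplicial, with $\dim P\leq n$. Suppose that each triangle of $X$ is the image of at most $d$ simplices, and each vertex or edge is the image of at most $m$ simplices. Then
\[
\mult(P)\leq C_n\big(d\cdot\mult(X)+(D+3)m\big).
\]
\end{lemma}

\begin{proof}
Let $(T,f)$ be a generic pair realizing $\mult(X)$. Consider the sets $\Delta\cap q^{-1}(\sigma)$, where $\Delta\in P$, $\sigma\in T$, and the interior of $\sigma$ lies in the interior of $q(\Delta)$. They decompose $P$ into convex cells, each with a number of faces bounded in terms of $n$. The map $f\circ q$ is affine on such a cell and has image $f(\sigma)$.

A simplex $\sigma$ contained in $X^{(1)}$ gives at most $m$ cells. Any other $\sigma$ gives at most $d$ cells. By \eqref{generic}, a point lies in the images of at most $d\cdot\mult(X)+(D+3)m$ cells. Barycentric subdivision multiplies this number by at most $C_n$.
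\end{proof}

We give simplicial complexes the path metric in which all simplices are regular with unit edges.

\begin{lemma}\label{multwaist}
Let $M^n$ have bounded geometry. Let $X$ be a connected simplicial complex of dimension at most $2$ and degree at most $L$. Suppose that there is an $L$-Lipschitz map $q:M\to X$ under which every closed simplex has preimage of volume at most $L$. Then
\[
\wst(M)\leq C(n,L)\cdot\mult(X).
\]
\end{lemma}

\begin{proof}
A manifold of bounded geometry is bi-Lipschitz homeomorphic to a simplicial complex $P$, with degree and bi-Lipschitz constant bounded in terms of $n$; see \cite{BDG} and \cite{MW}. After a bounded number of barycentric subdivisions of $P$, the map $q$ has a simplicial approximation $P\to X$. By the volume hypothesis, each simplex of $X$ is the image of boundedly many simplices. Lemma \ref{pullback} gives $\mult(P)\leq C\,\mult(X)$.

Let $(T,f)$ be a generic pair realizing $\mult(P)$. The map $f$ has rank $2$ on every $n$-simplex of $T$. So each fiber is a union of at most $\mult(P)$ convex sets of dimension at most $n-2$ and diameter at most $1$.
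\end{proof}

\section{Filling many parallel loops at once}\label{concentrate}

Fix an integer $a\geq2$, and put
\[
b=a^2-1,\qquad\nu=\frac{\log a}{\log b}.
\]
Then $\sqrt b<a<b$, so $\frac12<\nu<1$. Moreover, $\nu\to\frac12$ as $a\to\infty$.

\begin{proposition}\label{step}
For every $D$ there are $D'$ and $C$, depending only on $D$ and $a$, with the following property. For every simplicial $D$-expander $X$ and every sufficiently large $E\in\mathcal{E}$, there is a simplicial $D'$-expander $X'$ with
\[
|X'|\geq|X|\cdot|E|\qquad\text{and}\qquad\mult(X')\leq C\big(|E|^\nu\,\mult(X)+|E|\big).
\]
How large $E$ must be depends only on $a$.
\end{proposition}

The proof occupies \S\ref{construction}--\S\ref{multbound}. There, $C$ denotes constants depending only on $D$ and $a$.

\subsection{The construction}\label{construction}

Use Lemma \ref{tree} to regard the vertices of the $b$-ary tree of depth $r$ as vertices of $E$. The leaves have \emph{height} $0$ and the root $o$ has height $r$. For every tree vertex $x\neq o$, let $x^+$ be its parent, and fix an edge path $\pi_x$ in $E$ of length at most $\ell$ from $x^+$ to $x$.

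Let $G=X^{(1)}$. For each triangle $t$ of $X$, choose a vertex $v_t$ of $t$, and regard $\p t$ as a loop based at $v_t$. Start with the 2-skeleton of the product $G\times E$. For each $t$, enlarge it as follows.

\begin{itemize}
\item[(a)] For a leaf $x$, let $\gamma_{t,x}$ be the existing loop $\p t\times\{x\}$. For any other tree vertex $x$, attach a new edge $\gamma_{t,x}$ with both ends at $(v_t,x)$.
\item[(b)] For each tree vertex $x\neq o$, attach a face along
\[
\gamma_{t,x^+}^{-1}\cdot\pi_x\cdot\gamma_{t,x}^{\,a}\cdot\pi_x^{-1},
\]
where $\pi_x$ is taken in $\{v_t\}\times E$.
\item[(c)] Attach one face along $\gamma_{t,o}$.
\end{itemize}

Call the resulting polygonal complex $Y$, and put $X'=Y^\Delta$. Then $|X'|\geq|Y|=|X|\cdot|E|$. The tree vertices are distinct and $E$ has bounded degree, so boundedly many paths $\pi_x$ pass through any vertex. Hence $Y$ has degree at most $C$.

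\subsection{The spectral gap}

\begin{lemma}\label{Ygap}
$Y$ is a $C$-expander.
\end{lemma}

\begin{proof}
The 1-skeleton of $Y$ contains the Cartesian product of the graphs $G$ and $E^{(1)}$, and has the same vertices. Applying \eqref{gap0} in each factor gives \eqref{gap0} for $Y$.

Let $\alpha\in C^1(Y)$ and $\varepsilon=\|\delta\alpha\|$. We subtract coboundaries from $\alpha$ until $\|\alpha\|\leq C\varepsilon$.

\emph{The periods.} Put $p(t,x)=\alpha(\gamma_{t,x})$. These numbers are unchanged when we subtract a coboundary. The value of $\delta\alpha$ on a face of type (b) is $a\,p(t,x)-p(t,x^+)$, and on a face of type (c) it is $p(t,o)$.

Let $P_i$ be the $\ell^2$ norm of $p$ over all $t$ and all $x$ of height $i$. For $i<r$, let $\varepsilon_i$ be the norm of $\delta\alpha$ on the faces of type (b) with $x$ of height $i$. Let $\varepsilon_r$ be its norm on the faces of type (c). Since each parent has $b$ children,
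\[
aP_i\leq\sqrt b\,P_{i+1}+\varepsilon_i\quad(i<r),\qquad P_r=\varepsilon_r.
\]
Take $\ell^2$ norms in $i$ and use $\sum\varepsilon_i^2\leq\varepsilon^2$. Because $\sqrt b<a$, we obtain
\begin{equation}\label{periods}
\|p\|\leq\frac{\varepsilon}{1-\sqrt b/a}.
\end{equation}
In particular, $\alpha$ has norm at most $C\varepsilon$ on the new edges.

\emph{The $E$ direction.} On $G\times E$, the cochain $\alpha$ consists of a 1-cochain $\alpha_v$ on $E$ for each vertex $v$ of $G$, and a 0-cochain $\alpha_e$ on $E$ for each edge $e$ of $G$. Apply \eqref{gap1} on each $\{v\}\times E$. After subtracting a coboundary,
\[
\sum_v\|\alpha_v\|^2\leq C\varepsilon^2.
\]
If $e$ runs from $v$ to $w$, then $\delta\alpha$ equals $\pm(\alpha_w-\alpha_v-\delta\alpha_e)$ on the squares over $e$. Hence $\sum_e\|\delta\alpha_e\|^2\leq C\varepsilon^2$. Let $\bar\alpha(e)$ be the mean of $\alpha_e$, and put $\beta_e=\alpha_e-\bar\alpha(e)$. By \eqref{gap0} for $E$,
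\begin{equation}\label{fluctuation}
\sum_e\|\beta_e\|^2\leq C\varepsilon^2.
\end{equation}

\emph{The $X$ direction.} Regard $\bar\alpha$ as a 1-cochain on $X$. For every triangle $t$ and every leaf $x$,
\[
\delta\bar\alpha(t)=p(t,x)-\sum_{e\subset t}\pm\beta_e(x).
\]
Square this and sum over $t$ and over the $b^r\geq c|E|$ leaves. By \eqref{periods} and \eqref{fluctuation}, $|E|\cdot\|\delta\bar\alpha\|^2\leq C\varepsilon^2$. Since $X$ is a $D$-expander, there is $\psi\in C^0(X)$ with
\[
|E|\cdot\|\bar\alpha-\delta\psi\|^2\leq C\varepsilon^2.
\]
Subtract the coboundary of $(v,x)\mapsto\psi(v)$. This replaces $\bar\alpha$ by $\bar\alpha-\delta\psi$ and leaves $p$, $\alpha_v$ and $\beta_e$ unchanged. Now $\|\alpha\|\leq C\varepsilon$.
\end{proof}

By Lemma \ref{subdivide}, $X'$ is a $D'$-expander.

\subsection{The multiplicity}\label{multbound}

\begin{lemma}\label{collapse}
There are a linear subdivision $P$ of $X'$ and a simplicial map $q:P\to X$ such that each triangle of $X$ is the image of $a^r$ simplices, and each vertex or edge is the image of at most $C|E|$ simplices.
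\end{lemma}

\begin{proof}
On the product part, send each vertex of $X'$ lying over a vertex $v$ of $G$ to $v$. Send each vertex lying over the interior of an edge $e$ to the initial vertex of $e$. This defines a simplicial map to $G$, with at most $C|E|$ simplices over each vertex or edge.

Fix $t$. Identify $\p t$ with $\IR/3\IZ$ so that the vertices are the integers and $v_t=0$. We define $q$ on the cells attached for $t$.

\begin{itemize}
\item[(a)] Let $x$ have height $i\geq1$. The loop $\gamma_{t,x}$ consists of four edges of $X'$. Send three of them to $v_t$. Divide the fourth into $3a^i$ equal edges, and wrap it $a^i$ times around $\p t$. Now $q(\gamma_{t,x})$ has degree $a^i$ for every $x$ of height $i$, including the leaves.

\item[(b)] Let $x$ have height $i<r$. The boundary of its face of type (b) maps to $\p t$ with degree $a\cdot a^i-a^{i+1}=0$. Lift this boundary map to $\IR$, starting at $0$. The lift has absolute value at most $3a^{i+1}$ and is integral at vertices. Extend it affinely over the triangles of $X'$ in the face, with value $0$ at the interior vertices. Cut these triangles along the integer level sets, and triangulate the pieces without new vertices. This gives a simplicial map from the face to $\p t$, using at most $Ca^i$ simplices.

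\item[(c)] In the face of type (c), exactly one triangle of $X'$ contains the edge that was divided into $3a^r$ parts. Subdivide this triangle by coning from the opposite vertex, and send all interior vertices of the face to $v_t$. Exactly $a^r$ of the resulting triangles map onto $t$. The other simplices of the face, at most $Ca^r$ in number, map into $\p t$.
\end{itemize}

These subdivisions and maps agree on common edges. There are $b^{r-i}$ tree vertices of height $i$. Since $a<b$, the number of simplices used for $t$ is at most
\[
C\sum_{i=0}^rb^{r-i}a^i\leq Cb^r\leq C|E|.
\]
Each vertex or edge of $X$ lies in at most $D$ triangles, so the lemma follows.
\end{proof}

We have $a^r=(b^r)^\nu\leq|E|^\nu$ and $\mult(X')\leq\mult(P)$. Thus Lemmas \ref{collapse} and \ref{pullback} complete the proof of Proposition \ref{step}.

\subsection{Iteration}

\begin{corollary}\label{iterate}
For every $s>\frac12$ there are $D$, $C$ and arbitrarily large simplicial $D$-expanders $X$ with $\mult(X)\leq C|X|^s$.
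\end{corollary}

\begin{proof}
Call an exponent $s$ \emph{admissible} if the conclusion holds for it. The complexes $E^\Delta$ show that $1$ is admissible.

Suppose that $s>\nu$ is admissible, and let $X$ be a large complex in a corresponding family. Choose $E\in\mathcal{E}$ with
\[
|X|^{s/(1-\nu)}\leq|E|\leq256\,|X|^{s/(1-\nu)}.
\]
Proposition \ref{step} gives $\mult(X')\leq C|X|^{s/(1-\nu)}$ and $|X'|\geq|X|^{(1-\nu+s)/(1-\nu)}$. Its constants do not depend on the choice of $X$ in the family. So $s'=s/(1-\nu+s)$ is admissible. Moreover,
\[
0<s'-\nu=\frac{(1-\nu)(s-\nu)}{1-\nu+s}\leq\frac{s-\nu}{2}.
\]
By finitely many such steps, every exponent greater than $\nu$ is admissible. Now let $a\to\infty$.
\end{proof}

\section{From complexes to manifolds}\label{manifolds}

\begin{proposition}\label{realize}
Let $n\geq3$ and $D\geq1$. There is $C=C(n,D)$ such that every simplicial $D$-expander $X$ determines a closed oriented $n$-manifold $M$ of bounded geometry with
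\[
\vol(M)\geq|X|/C,\qquad\lambda(M)\geq1/C,\qquad\wst(M)\leq C\,\mult(X).
\]
\end{proposition}

We thicken the 1-skeleton of $X$ and perform surgery on the boundaries of the triangles. In dimension three the meridians create new cycles, which we control by taking a large surgery coefficient. Expanding rational homology 3-spheres were first obtained by Zung \cite{Zung}, and this step is in the spirit of his construction.

\subsection{Notation and setup}

For each edge $e$ of $G=X^{(1)}$, let $N_e=S^{n-1}\times[0,1]$. For each vertex $v$, let $N_v$ be $S^n$ with one open ball removed for every edge at $v$. Glue these pieces according to $G$ to obtain a closed oriented manifold $N$. Let $N_v^+$ be the union of $N_v$ and the adjacent $N_e$. It is simply connected.

For each triangle $t$, choose an embedded circle $L_t\subset N$ following $\p t$. It crosses $N_e$ in a segment $\{z\}\times[0,1]$ for each edge $e$ of $t$, and crosses $N_v$ in an arc for each vertex $v$ of $t$. Since $n\geq3$, we may take these circles disjoint. Give them disjoint, positively oriented tubular neighborhoods, lying in the same pieces, with coordinates
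\[
(s,r,\theta)\in\IR/\IZ\times[0,3]\times S^{n-2}.
\]
Here $(r,\theta)$ are polar coordinates on the normal disc. For $n=3$, identify $S^1$ with $\IR/\IZ$.

Let $N^\circ$ be the complement of the tubes $\{r<1\}$. Form $M$ by gluing a copy $Q_t$ of $D^2\times S^{n-2}$ to each boundary component, by the map
\[
(s,\theta')\mapsto
\begin{cases}(s,1,\theta')&\text{if }n\geq4,\\ (s,1,\theta'+Ks)&\text{if }n=3.\end{cases}
\]
The integer $K=K(D)$ will be fixed below. Put $Q_t^+=Q_t\cup\{1\leq r\leq3\}$. For $n\geq4$ we have $H^1(Q_t^+,\IR)=0$, and we put $\omega_t=0$. For $n=3$, this group is spanned by the closed form $\omega_t$ equal to $d\theta'$ on $Q_t$ and to $d\theta-K\,ds$ on $\{1\leq r\leq3\}$.

Since $X$ has degree at most $D$, the metric on $N$, the circles and their coordinates can be drawn from a finite list of local models depending only on $n$ and $D$. Extend the metric of $N^\circ$ over the $Q_t$, again using finitely many models, which may now depend on $K$. Below, $C_0$ denotes constants depending only on $n$ and $D$, while $C$ may also depend on $K$.

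We use three standard facts on the compact pieces, with uniform constants because there are finitely many models.
\begin{itemize}
\item The Poincar\'e inequality for functions holds on each connected piece.
\item A function on the collar $\{1\leq r\leq2\}$ extends over $Q_t$, and also over $\{r\leq1\}$, with Dirichlet energy at most a constant times its energy on the collar.
\item A smooth 1-form $\alpha$ on a compact manifold with boundary is the sum of a closed form and a smooth form $\beta$ with $\|\beta\|\leq\mathrm{const}\cdot\|d\alpha\|$. This follows from Hodge theory with boundary conditions \cite{Schwarz}.
\end{itemize}

\subsection{The gap on functions}

\begin{lemma}\label{functions}
The first positive eigenvalues of $N$ and $M$ on functions are at least $1/C$.
\end{lemma}

\begin{proof}
Let $u$ be a function on $N$, and let $u_v$ be its mean on $N_v^+$. Then $\|u-u_v\|_{L^2(N_v^+)}\leq C\|du\|_{L^2(N_v^+)}$. Comparing these estimates on the overlaps $N_e$ shows that the cochain $v\mapsto u_v$ has coboundary of norm at most $C\|du\|$. By \eqref{gap0}, $\|u-c\|\leq C\|du\|$ for some constant $c$.

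If $u$ is a function on $M$, extend $u|_{N^\circ}$ to $N$. The previous case gives $\|u-c\|_{L^2(N^\circ)}\leq C\|du\|$. The Poincar\'e inequality on the $Q_t^+$ extends this bound to all of $M$.
\end{proof}

\subsection{The gap on 1-forms}

Fix a smooth function on $[0,1]$ equal to $0$ near $0$ and to $1$ near $1$. Let $\chi_e$ be the induced function on $N_e$, increasing in the direction of $e$. For $A\in C^1(X)$, put
\[
\xi(A)=\sum_eA(e)\,d\chi_e.
\]
This is a closed 1-form on $N$ with $\|\xi(A)\|\leq C_0\|A\|$. It is exact when $A$ is a coboundary, and its integral over $L_t$ is $\delta A(t)$.

\begin{lemma}\label{formsN}
Every smooth 1-form $\alpha$ on $N$ can be written as
\[
\alpha=d\phi+\xi(A)+\beta,\qquad\text{with }\|\beta\|\leq C_0\|d\alpha\|\text{ and }\|A\|\leq D\|\delta A\|.
\]
\end{lemma}

\begin{proof}
On $N_v^+$, write $\alpha=d\phi_v+\beta_v$ with $\|\beta_v\|\leq C_0\|d\alpha\|_{L^2(N_v^+)}$. Let $e$ run from $v$ to $w$. On $N_e$ we have $d(\phi_v-\phi_w)=\beta_w-\beta_v$. So $\phi_v-\phi_w=A(e)+u_e$ there, with $A(e)$ constant and $\|u_e\|\leq C_0(\|\beta_v\|+\|\beta_w\|)$.

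Let $\phi=\phi_v$ on $N_v$, and $\phi=(1-\chi_e)\phi_v+\chi_e\phi_w$ on $N_e$. Then $\beta=\alpha-d\phi-\xi(A)$ equals $\beta_v$ on $N_v$, and equals
\[
(1-\chi_e)\beta_v+\chi_e\beta_w+u_e\,d\chi_e
\]
on $N_e$. This gives the first bound. For the second, use \eqref{gap1} to change $A$ by a coboundary, and absorb the change into $d\phi$.
\end{proof}

\begin{lemma}\label{formsM}
If $K$ is large enough in terms of $D$, then every smooth 1-form $\alpha$ on $M$ satisfies
\[
\inf_\phi\|\alpha-d\phi\|\leq C\|d\alpha\|.
\]
\end{lemma}

\begin{proof}
On $Q_t^+$, write $\alpha=d\phi_t+m_t\omega_t+\beta_t$ with $\|\beta_t\|\leq C\|d\alpha\|_{L^2(Q_t^+)}$. Here $m_t\in\IR$, and we take $m_t=0$ if $n\geq4$. Let $\zeta$ be a fixed cutoff equal to $1$ on $Q_t\cup\{1\leq r\leq2\}$ and to $0$ near $r=3$. Subtract $\sum_t\big(d(\zeta\phi_t)+\zeta\beta_t\big)$ from $\alpha$. The form $\sum_t\zeta\beta_t$ and its derivative both have norm at most $C\|d\alpha\|$. So it suffices to treat the case
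\[
\alpha=m_t\omega_t\quad\text{on }Q_t\cup\{1\leq r\leq2\},\text{ for all }t.
\]
Put $\varepsilon=\|d\alpha\|$, and regard $m=(m_t)$ as a 2-cochain on $X$.

\emph{Transfer to $N$.} Let $\eta_t$ be a closed $(n-1)$-form supported in the tube $\{r<1\}$ around $L_t$, pulled back from a fixed form of integral $1$ on the normal disc. For $n=3$, take $\eta_t=d(\psi(r)\,d\theta)$, where $\psi=0$ near $0$ and $\psi=1$ near $1$.

Extend $\alpha|_{N^\circ}$ to a smooth form $\alpha'$ on $N$. On the tube around $L_t$, let $\alpha'=0$ if $n\geq4$, and let $\alpha'=m_t(\psi(r)\,d\theta-K\,ds)$ if $n=3$. In both cases,
\[
\|d\alpha'\|\leq\varepsilon+C_0\|m\|\qquad\text{and}\qquad\int_N\alpha'\wedge\eta_t=-Km_t.
\]
Write $\alpha'=d\phi+\xi(A)+\beta$ as in Lemma \ref{formsN}. Integrating against $\eta_t$ gives $-Km_t=\delta A(t)+\int_N\beta\wedge\eta_t$. The tubes are disjoint, so
\begin{equation}\label{longitude}
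\|\beta\|+\|\delta A+Km\|\leq C_0(\varepsilon+\|m\|).
\end{equation}
The constant in \eqref{longitude} involves only the geometry of $N$. We fix $K\geq C_0+1$.

\emph{The meridians.} Let $n=3$. Since $\xi(A)$ is closed,
\[
0=\int_N\xi(A)\wedge d\alpha'=\langle m,\delta A\rangle+\int_{N^\circ}\xi(A)\wedge d\alpha.
\]
Using $\|A\|\leq D\|\delta A\|$ and then \eqref{longitude}, we get
\[
|\langle m,\delta A\rangle|\leq C\varepsilon\|\delta A\|\leq C\varepsilon(\varepsilon+\|m\|).
\]
Therefore
\[
K\|m\|^2=\langle m,\delta A+Km\rangle-\langle m,\delta A\rangle\leq C_0\|m\|^2+C\varepsilon(\varepsilon+\|m\|).
\]
By the choice of $K$, this yields $\|m\|\leq C\varepsilon$. For $n\geq4$, the same bound is trivial.

\emph{Conclusion.} By \eqref{longitude}, the norms of $\beta$, $\delta A$ and $A$ are now at most $C\varepsilon$. Hence $\|\alpha-d\phi\|_{L^2(N^\circ)}\leq C\varepsilon$. On the union of the $Q_t$ and the collars $\{1\leq r\leq2\}$, the form $\alpha$ has norm at most $C\|m\|\leq C\varepsilon$. So $d\phi$ has norm at most $C\varepsilon$ on the collars. Extend $\phi|_{N^\circ}$ over the $Q_t$ with controlled energy. The resulting function satisfies $\|\alpha-d\phi\|_{L^2(M)}\leq C\varepsilon$.
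\end{proof}

\subsection{Proof of Theorem \ref{upper}}

\begin{proof}[Proof of Proposition \ref{realize}]
There are finitely many local models, so rescaling by a constant depending only on $n$ and $D$ gives $M$ bounded geometry. Clearly $\vol(M)\geq|X|/C$. Lemma \ref{functions} bounds the spectrum on exact 1-forms from below, and Lemma \ref{formsM} does so on coclosed 1-forms. Thus $\lambda(M)\geq1/C$.

Define $q:N\to G$ by collapsing each $N_v$ to $v$ and projecting each $N_e$ to $e$. It maps $\p Q_t$ into $\p t$. Since $t$ is convex, $q|_{N^\circ}$ extends to a $C$-Lipschitz map $M\to X$ taking $Q_t$ into $t$. The preimage of each simplex has volume at most $C$. By Lemma \ref{multwaist}, $\wst(M)\leq C\,\mult(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Apply Proposition \ref{realize} to the complexes of Corollary \ref{iterate} with $s=\frac12+\frac\epsilon2$. The resulting manifolds have volumes tending to infinity, a uniform lower bound on $\lambda(M)$, and $\wst(M)\leq C\,\vol(M)^s$. Discard finitely many of them to absorb $C$.
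\end{proof}

\section{Applications}\label{applications}

The same constructions show that Theorem \ref{lower} cannot be extended in two natural directions.

\subsection{Positive first Betti number}

\begin{proposition}
For every $n\geq3$ there are closed $n$-manifolds of bounded geometry and arbitrarily large volume whose positive 1-form eigenvalues are uniformly bounded below, and whose waists are uniformly bounded above.
\end{proposition}

\begin{proof}
Take the manifolds $N$ of \S\ref{manifolds} for $X=E^\Delta$, $E\in\mathcal{E}$, rescaled to have bounded geometry. Lemma \ref{functions} gives the gap on exact 1-forms. By Lemma \ref{formsN}, every 1-form $\alpha$ lies within $C_0\|d\alpha\|$ of a closed form. This gives the gap on coexact 1-forms. By \eqref{generic}, $\mult(G)$ is bounded. Now apply Lemma \ref{multwaist} to $q:N\to G$.
\end{proof}

\subsection{Codimension three}

\begin{proposition}
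For every $n\geq6$ there are closed $n$-manifolds of bounded geometry and arbitrarily large volume whose Laplacians on 1-forms and 2-forms are uniformly positive, and which admit Lipschitz maps to $\IR^3$ with fibers of uniformly bounded $\mathcal{H}^{n-3}$-measure.
\end{proposition}

\begin{proof}
Take $M_j\times S^{n-3}$, with $M_j$ as in Theorem \ref{upper} for dimension three. On 1-forms and 2-forms, the Laplacians of both factors are uniformly positive. Separation of variables gives the same for the product.

By Hilden \cite{Hilden} and Montesinos \cite{Montesinos}, every closed orientable 3-manifold is a piecewise linear 3-fold branched cover of $S^3$. Compose with a piecewise linear map $S^3\to\IR^3$ which is at most two-to-one. Each fiber of the resulting map $M_j\times S^{n-3}\to\IR^3$ consists of at most six copies of $S^{n-3}$.
\end{proof}

\end{document}
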